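\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\bP}{\boldsymbol{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
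\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Approximation with prime denominators in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Given a number field $K$, we study the approximation of points of
  $K\otimes\Rr$ by fractions whose denominator generates a prime ideal.
  We prove unconditionally that Matom\"aki's exponent $1/3$ holds in
  every number field, except at points subject to an explicit algebraic
  obstruction, and for those points we determine the exact exponent.
  The proof uses neither Kloosterman sums nor a lower-bound sieve, even
  for $K=\Qq$.
\end{abstract}

\maketitle

\section{Introduction}

Dirichlet's Theorem provides, for each irrational real number $\alpha$,
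infinitely many fractions with $|\alpha-b/n|\leq n^{-2}$. A classical
problem asks how much of this survives when the denominator has to be a
prime $p$, that is, for which $\theta$ the inequality
\[
  \Bigl|\alpha-\frac{b}{p}\Bigr|\leq p^{-1-\theta}
\]
has infinitely many solutions. This is expected for all $\theta<1$.
Vinogradov~\cite{Vin} proved it for $\theta<1/5$. The bound was raised
to $1/4$ by Vaughan~\cite{Vau}, to $3/10$ and $7/22$ by
Harman~\cite{Har83,Har96}, to $9/28$ by Jia~\cite{Jia}, to $16/49$ by
Heath-Brown and Jia~\cite{HBJ}, and to $1/3$ by Matom\"aki~\cite{Mat}.
Matom\"aki's proof combines Harman's sieve with bounds for averages of
Kloosterman sums, and it matches the exponent given by a direct
application of the Generalized Riemann Hypothesis.

Our subject is the same question over a number field $K$ of degree $d$,
with ring of integers $\OO$. Put $K_\infty=K\otimes_{\Qq}\Rr$. Each of
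the $d$ embeddings $\sigma\colon K\to\Cc$ extends to $K_\infty$, and for
$y\in K_\infty$ we write
\[
  |y|=\max_\sigma|\sigma(y)|,\qquad N(y)=\prod_\sigma|\sigma(y)|,\qquad
  \|y\|=\min_{b\in\OO}|y-b|.
\]
A \emph{prime element} is a generator of a non-zero prime ideal of
$\OO$. For $\alpha\in K_\infty\setminus K$, let $\theta_K(\alpha)$ be
the supremum of those $\theta$ for which
\begin{equation}\label{eq-main}
  \Bigl|\alpha-\frac{b}{\pi}\Bigr|\leq N(\pi)^{-(1+\theta)/d}
\end{equation}
has solutions with $b\in\OO$ and with prime elements $\pi$ of
arbitrarily large norm.

The case of $\Qq(i)$ was first studied by Baier~\cite{Bai}, and
Harman~\cite{Har19} obtained the exponent $7/22$ there. Other quadratic
fields were treated, under restrictions on the class number or on
$\alpha$, by Baier and Technau~\cite{BT} and by Baier and
Mazumder~\cite{BMa}. Their exponent $1/4$ was improved to $7/22$
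in~\cite{BMT}. Baier, Das and Molla~\cite{BDM} then reached $1/3$ for
all quadratic fields, assuming the Riemann Hypothesis for Hecke
$L$-functions. We are not aware of any result in higher degree.

We remove both the hypothesis and the restriction on the degree. The
simplest form of our result is the following.

\begin{theorem}\label{th-simple}
  Let $K$ be a number field and $\alpha\in K_\infty\setminus K$. Suppose
  either that $d\leq 4$, or that $\sigma(\alpha)\notin\sigma(K)$ for
  every embedding $\sigma$. Then $\theta_K(\alpha)\geq 1/3$.
\end{theorem}

Proofs of the Riemann Hypothesis have very recently been announced for
Dirichlet $L$-functions (by Alp\"oge; see also~\cite{Liu}) and for Hecke
characters of finite order~\cite{ERH}. Such characters suffice for the
conditional argument when $\OO^\times$ is finite. Granting these
announcements, the exponent $1/3$ may therefore be regarded as known for
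imaginary quadratic fields. When $\OO^\times$ is infinite, the argument
of~\cite{BDM} requires Gr\"o\ss encharaktere of infinite order, which
these results do not cover. To our knowledge, Theorem~\ref{th-simple}
is new for every such field. We make no use of the announced results.

Some condition beyond $\alpha\notin K$ is needed in general, and it is
governed by the following invariant.

\begin{definition}
  For $\alpha\in K_\infty$, we put
  \[
    t(\alpha)=\min_{\xi\in K}\
    |\{\sigma\,\mid\,\sigma(\alpha)\neq\sigma(\xi)\}|.
  \]
  We call $\alpha$ \emph{generic} if $t(\alpha)\geq d/2$, and
  \emph{degenerate} if $0<t(\alpha)<d/2$. We call $\alpha$ \emph{badly
    approximable} if $|q|\,\|q\alpha\|\gg 1$ for all non-zero $q\in\OO$.
\end{definition}

Our main theorem gives a lower bound of the expected order of magnitude
for the number of solutions, and it lets us prescribe the direction
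of~$\pi$.

\begin{theorem}\label{th-main}
  Let $\alpha\in K_\infty\setminus K$ and $t=t(\alpha)$. Let $\theta$
  satisfy
  \[
    0<\theta<\frac13,\qquad \theta(d-t)<t,
  \]
  and let $\Omega\subset K_\infty$ be a non-empty open set. There is an
  unbounded set of real numbers $X\geq 2$ for which
  \[
    |\{\pi\in X\Omega\,\mid\, \pi\text{ is a prime element and }
    \|\pi\alpha\|\leq X^{-\theta}\}|
    \gg \frac{X^{d(1-\theta)}}{\log X}.
  \]
  If $\alpha$ is degenerate or badly approximable, this holds for all
  sufficiently large $X$.
\end{theorem}

The second condition on $\theta$ cannot be relaxed, except possibly at
the endpoint.

\begin{proposition}\label{pr-converse}
  If $0<t(\alpha)<d$, then
  $\theta_K(\alpha)\leq t(\alpha)/(d-t(\alpha))$.
\end{proposition}

If $\Omega$ has compact closure in $K_\infty^\times$, the prime elements
counted in Theorem~\ref{th-main} satisfy~\eqref{eq-main} up to a
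constant factor. We thus obtain the following classification, which
contains Theorem~\ref{th-simple}.

\begin{corollary}
  Let $\alpha\in K_\infty\setminus K$. Then $\theta_K(\alpha)\geq 1/3$
  if and only if $t(\alpha)\geq d/4$. If $t(\alpha)\leq d/4$, then
  \[
    \theta_K(\alpha)=\frac{t(\alpha)}{d-t(\alpha)}.
  \]
\end{corollary}

For instance, if $K$ is a totally real quintic field and
$\alpha=(1,0,0,0,0)$, then $\theta_K(\alpha)=1/4$.

The idea of the proof is already visible for $K=\Qq$. Following
Heath-Brown and Jia~\cite{HBJ} (see also~\cite[\S\,2]{BMo}), we take a
good approximation $a/q$ to $\alpha$, and we look for primes $p\asymp X$
such that $ap\equiv v\mods{q}$ with $|v|\leq V$. Here $q$ is about
$X^{(1+\theta)/2}$ and $V=qX^{-\theta}$, so that $XV$ exceeds $q^2$
when $\theta<1/3$. We then exploit two freedoms.

The first is that we may \emph{choose the residues $v$}. We keep only
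those that are products of many short factors. In a bilinear sum over
$amn\equiv v\mods{q}$, these factors can be shared between $m$ and $n$
so as to form two character sums of length at least $q$, with one short
factor left over. Orthogonality is sharp for the two long sums, so any
power saving in the short one suffices.

The second is that we may \emph{choose the modulus $q$}. At suitable
scales, the good denominators for $\alpha$ contain an arithmetic
progression whose length is a small power of $X$. A duality argument
gives the required saving for most moduli in this progression.

Combining a pointwise bound for a short factor with mean values for the
others is a familiar device, used for instance by Matom\"aki and
Radziwi\l\l~\cite{MR} and by Matom\"aki and Ter\"av\"ainen~\cite{MT}.
The duality argument is that of Hal\'asz and Montgomery~\cite{Mon}. The
progression structure of the set of good denominators has been used to
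control a multiplicative quantity on average by Chow~\cite{Chow} and by
Hauke and Kowalski~\cite{HK}, in the case of Euler's function.

The bilinear argument is given in Section~\ref{sec-weights}, and
Section~\ref{sec-generic} applies it to generic $\alpha$. For degenerate
$\alpha$, the congruence has to be replaced by an archimedean condition.
This is done in Section~\ref{sec-degenerate}, which ends with the proof
of Proposition~\ref{pr-converse}.

\begin{remark}
  (1) The method depends on the homogeneity of the problem. For
  $\|\pi\alpha+\beta\|$ with arbitrary $\beta$, as in~\cite{Har19}, the
  residues $v$ lie in a shifted box and cannot be factored in the same
  way. We obtain nothing in that case.

  (2) It seems reasonable to expect that $\theta_K(\alpha)\geq 1$ for
  generic $\alpha$, and that Proposition~\ref{pr-converse} is sharp for
  all degenerate $\alpha$. Our results stop at $1/3$. Over
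  $\mathbf{F}_q(T)$, with $q$ large in terms of the odd characteristic,
  Molla~\cite{Mol} has gone beyond this exponent.
\end{remark}

\subsection*{Notation}

Throughout, $X$ is a large real number and $x=X^d$. Implied constants
may depend on $K$, $\alpha$, $\theta$, $\Omega$, on fixed parameters and
test functions, and on an arbitrarily small $\eps>0$. We say that
$y\in K_\infty$ \emph{has size} $Y$ if $|\sigma(y)|\asymp Y$ for all
$\sigma$. Lebesgue measure on $K_\infty$ is normalised so that $\OO$ has
covolume $1$. We write $\|F\|_A$ for the $C^A$-norm of a function $F$,
and $e(z)=\exp(2\pi iz)$.

Gothic letters denote non-zero integral ideals. The functions $\Lambda$,
$\mu$ and $\varphi$ are those of $K$, and on an element they are
evaluated at the ideal it generates. We use the divisor bound for ideals
without comment. A character modulo $q$ is a character of
$(\OO/q\OO)^\times$, extended by zero. It need not be trivial on units.

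\section{Preliminaries}

By Dirichlet's unit theorem, any $y\in K_\infty^\times$ can be
multiplied by a unit so as to have size $N(y)^{1/d}$. The unit may be
taken congruent to $1$ modulo any fixed ideal. There are only $O(1)$
units of size $1$, so a principal ideal has $O(1)$ generators of a given
size.

All our lattice point counts come from the next lemma.

\begin{lemma}\label{lm-lattice}
  Let $\fa$ be an ideal, $y_0\in K_\infty$ and $Y\in K_\infty^\times$.

  \emph{(1)} The number of $n\in\fa$ with $|(n-y_0)/Y|\ll 1$ is
  $\ll 1+N(Y)/N\fa$.

  \emph{(2)} If $F$ is smooth and supported in a fixed ball of
  $K_\infty$, then for any integer $A>d$ we have
  \[
    \sum_{n\in\fa}F\Bigl(\frac{n-y_0}{Y}\Bigr)
    =\frac{N(Y)}{N\fa}\int F
    +O_A\Bigl(\|F\|_A\min\Bigl(1,\frac{N\fa}{N(Y)}\Bigr)^{A/d-1}\Bigr).
  \]
\end{lemma}

\begin{proof}
  The lattice $Y^{-1}\fa$ has covolume $r^d=N\fa/N(Y)$. Its non-zero
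  elements satisfy $|y|\geq N(y)^{1/d}\geq r$, so (1) follows by
  packing. This also gives (2) when $r\geq 1$.

  The dual lattice for the trace form is $Y\fa^{-1}\mathfrak{d}^{-1}$,
  where $\mathfrak{d}$ is the different. By the same argument, its
  points are $\gg r^{-1}$ apart. For $r<1$, Poisson summation therefore
  bounds the error by
  \[
    \ll r^{-d}\|F\|_A\sum_{z\neq 0}|z|^{-A}\ll \|F\|_A\,r^{A-d},
  \]
  where $z$ runs over the dual lattice.
\end{proof}

Since $y_0$ is arbitrary, the lemma applies equally to cosets of $\fa$.

The only deep fact about primes that we need is Hecke's equidistribution
theorem for a fixed modulus~\cite{Hec}, in the following weak form (see
also Mitsui~\cite{Mit}).

\begin{proposition}[Hecke]\label{pr-hecke}
  Let $g\geq 1$ be a fixed integer. Let $W\geq 0$ be a fixed non-zero
  continuous function with compact support in $K_\infty^\times$. For $X$
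  large enough, we have
  \[
    \sum_{\pi\equiv 1\mods{g}}W\Bigl(\frac{\pi}{X}\Bigr)\log N(\pi)
    \asymp X^d,
  \]
  where the sum is over prime elements.
\end{proposition}

We pass from primes to bilinear sums with Vaughan's identity.

\begin{lemma}\label{lm-vaughan}
  Let $U=x^u$ with $0<u<1/3$ fixed, and let $f$ be a function on $\OO$
  supported on elements of size $X$. Assume that
  \[
    \sum_{n\in\fm}f(n)(\log N(n))^j\ll 1
    \qquad (N\fm\leq U,\ j\in\{0,1\}).
  \]
  Assume also that
  \begin{equation}\label{eq-type2}
    \sum_n f(n)\sum_{\fm\fl=n\OO}a_{\fm}b_{\fl}\ll E
  \end{equation}
  whenever $M,L\geq U$ and the coefficients are bounded by $1$ and
  supported on $M<N\fm\leq 2M$ and $L<N\fl\leq 2L$. Then
  \[
    \sum_n\Lambda(n)f(n)\ll x^{\eps}(U+E).
  \]
\end{lemma}

\begin{proof}
  On ideals of norm $>U$, we have
  \[
    \Lambda=\mu_{\leq U}*\log N-(\mu_{\leq U}*\Lambda_{\leq U})*1
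    +\mu_{>U}*(\Lambda_{>U}*1),
  \]
  where the subscripts restrict the norm
  (compare~\cite[\S\,13.4]{IK}). The first assumption handles the first
  term, and the part of the second term in which the left factor has
  norm $\leq U$. In the rest of the second term, the left factor has
  norm in $(U,U^2]$. The right factor then has norm $\gg x/U^2$, which
  exceeds $U$. This part and the third term are covered
  by~\eqref{eq-type2}, after a dyadic decomposition.
\end{proof}

Finally, the degenerate case will use van der Corput's
estimate~\cite[Th.\,8.20]{IK}.

\begin{lemma}\label{lm-vdc}
  Let $j\geq 2$, and let $f$ be a smooth real function on an interval of
  length $L\geq 1$ with $0<\Delta\leq |f^{(j)}|\leq h\Delta$. The sum of
  $e(f(\ell))$ over the integers $\ell$ in this interval is
  \[
    \ll_j hL\Delta^{1/(2^j-2)}+L^{1-2^{2-j}}\Delta^{-1/(2^j-2)}.
  \]
\end{lemma}

\section{Factorable weights}\label{sec-weights}

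In this section, we fix an integer $g\geq 1$ and positive real numbers
$\theta$, $\eta$, $\kappa$ such that
\begin{equation}\label{eq-param}
  \theta+4\eta<\frac13,\qquad
  \theta+3\eta\leq\kappa\leq 1-\theta-8\eta.
\end{equation}
In the applications, $x^{\kappa}$ is the norm of the modulus or its
archimedean analogue. We put
\[
  V=X^{\kappa-\theta},\qquad U=x^{\theta+4\eta},\qquad
  k=\Bigl\lfloor\frac{\kappa-\theta}{\eta}\Bigr\rfloor-2\geq 1.
\]

Let $\PP$ be the set of prime elements $\varpi\equiv 1\mods{g}$ with
\[
  |\varpi|<2N(\varpi)^{1/d},\qquad
  x^{\eta}<N(\varpi)\leq x^{\eta+\eta/k}.
\]
Each $\varpi\in\PP$ has size $N(\varpi)^{1/d}$. Applying
Proposition~\ref{pr-hecke} to dyadic ranges of norms gives
\[
  \sum_{\varpi\in\PP}\frac{1}{N(\varpi)}\asymp 1.
\]
For a power of two $P$, let $\PP(P)$ be the set of $\varpi\in\PP$ with
$P<N(\varpi)\leq 2P$. The symbol $\bP=(P_1,\ldots,P_k)$ runs over the
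$O((\log x)^k)$ tuples of powers of two for which every $\PP(P_i)$ is
non-empty. We define $R_{\bP}>0$ by
\[
  R_{\bP}^d\,P_1\cdots P_k=V^d.
\]
There are $O(\log x)$ different values of $R_{\bP}$. Since
$2\eta\leq\kappa-\theta-k\eta<3\eta$, we have
\begin{equation}\label{eq-sizes}
  P_i\leq x^{2\eta},\qquad x^{\eta}\leq R_{\bP}^d\ll x^{3\eta}.
\end{equation}
Moreover
\begin{equation}\label{eq-mass}
  \sum_{\bP}R_{\bP}^d\prod_{i=1}^k|\PP(P_i)|
  \asymp V^d\Bigl(\sum_{\varpi\in\PP}\frac{1}{N(\varpi)}\Bigr)^k
  \asymp x^{\kappa-\theta},
\end{equation}
and this is unaffected by deleting $O(1)$ elements from $\PP$.

Given a fixed non-zero $W_0\in C_c^\infty(K_\infty^\times)$ with
$W_0\geq 0$, we define a weight on $\OO$ by
\begin{equation}\label{eq-w}
  w(v)=\sum_{\bP}\
  \sum_{\substack{u\varpi_1\cdots\varpi_k=v\\
      u\in\OO,\ \varpi_i\in\PP(P_i)}}
  W_0\Bigl(\frac{u}{R_{\bP}}\Bigr).
\end{equation}
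It is supported on elements of size $V$. A non-zero element of norm
$x^{O(1)}$ is divisible by only $O(1)$ elements of $\PP$, so
$w(v)\ll 1$. For a completely multiplicative function $\chi$, we write
\[
  S_P(\chi)=\sum_{\varpi\in\PP(P)}\chi(\varpi),\qquad
  S_{\bP}(\chi)=S_{P_1}(\chi)\cdots S_{P_k}(\chi).
\]

To deal with the class group, we choose an ideal $\fc_C$ in each ideal
class $C$, and a generator $\gamma_C$ of $\fc_C\fc_{C^{-1}}$. We fix a
positive rational integer $\gamma$ divisible by every $\gamma_C$.

Finally, we fix a non-zero $W\in C_c^\infty(K_\infty^\times)$ with
$W\geq 0$ and with support in $\Omega$, and we put
\[
  \NN=\{n\in\OO\,\mid\, n\equiv 1\mods{g},\ W(n/X)\neq 0\}.
\]
Both cases of Theorem~\ref{th-main} will be deduced from the following
criterion.

\begin{proposition}\label{pr-criterion}
  Let $\nu=\nu^\flat+\nu^\sharp$ be a function on $\NN$. Let $\chi$ be a
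  random completely multiplicative function on $\OO\setminus\{0\}$, with
  $|\chi|\leq 1$ and $|\chi(\gamma)|=1$. Assume the following.
  \begin{enumerate}
  \item We have $0\leq\nu\ll 1$ and $\nu^\flat\geq 0$, and
    $\nu^\flat(\pi)\gg x^{-\theta}$ for all prime elements $\pi\in\NN$.
  \item For $N\fm\leq U$ and $j\in\{0,1\}$, we have
    \[
      \sum_{n\in\NN\cap\fm}W\Bigl(\frac nX\Bigr)\nu^\sharp(n)
      (\log N(n))^j\ll 1.
    \]
  \item If $Z\geq x^\kappa$, and $(c_n)$ is bounded and supported on
    elements of size $Z^{1/d}$, then
    \[
      \EE\Bigl(\Bigl|\sum_n c_n\chi(n)\Bigr|^2\Bigr)\ll Z^2x^{-\kappa}.
    \]
  \item We have
    \[
      \nu^\sharp(n)=\sum_{\bP}
      \EE\bigl(\overline{\chi(n)}\,D_{\bP}\,S_{\bP}(\chi)\bigr)
    \]
    for random variables $D_{\bP}\ll R_{\bP}^d$. For some fixed $c>0$,
    these satisfy $D_{\bP}\ll R_{\bP}^dx^{-c}$ with probability
    $1-O(x^{-2})$.
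  \end{enumerate}
  Then, for $X$ large enough, we have $\nu(\pi)>0$ for
  $\gg x^{1-\theta}/\log x$ prime elements $\pi\in\NN$.
\end{proposition}

\begin{proof}
  Let $f(n)=W(n/X)\nu^\sharp(n)$ for $n\in\NN$, and $f(n)=0$ otherwise.
  We may assume that $c<1/3$. We claim that~\eqref{eq-type2} holds with
  $E=x^{1-\theta-c+\eps}$. The sum is empty unless $ML\asymp x$, so we
  assume this.

  We first pass from ideals to elements. Fix a class $C$, and restrict
  to $\fm\in C^{-1}$ and $\fl\in C$. Choose a generator $m$ of
  $\fm\fc_C$ of size $M^{1/d}$, and a generator $l$ of
  $\fl\fc_{C^{-1}}$ of size $L^{1/d}$. The generators of $\fm\fl$ are
  the elements $n=\upsilon ml/\gamma_C$ with $\upsilon\in\OO^\times$.
  The condition $W(n/X)\neq 0$ confines $\upsilon$ to a fixed finite
  set, so we may fix $\upsilon$. We may also fix the classes of $m$ and
  $l$ modulo $g\gamma$, and these determine whether
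  $n\equiv 1\mods{g}$. Since $|\chi(\gamma_C)|=1$, we have
  \[
    \chi(n)=\chi(\upsilon)\overline{\chi(\gamma_C)}\chi(m)\chi(l).
  \]
  The Fourier transform of $W$ on the group $K_\infty^\times$ is
  integrable. Fourier inversion therefore separates $m$ and $l$ in
  $W(n/X)$ at a bounded cost.

  By (4), it is now enough to prove that
  \begin{equation}\label{eq-goal}
    \EE\bigl(|D_{\bP}\,A(\chi)B(\chi)S_{\bP}(\chi)|\bigr)
    \ll x^{1-\theta-c}
  \end{equation}
  for each $\bP$. Here $A(\chi)=\sum a_m\chi(m)$ and
  $B(\chi)=\sum b_l\chi(l)$ have coefficients bounded by $1$, supported
  on elements of size $M^{1/d}$ and $L^{1/d}$ respectively. We have
  replaced $\overline{\chi}$ by $\chi$ in these two sums by conjugating
  their coefficients.

  The random variable in~\eqref{eq-goal} is always $\ll xV^d\leq x^2$.
  The exceptional event in (4) thus contributes $O(1)$.

  We next share the factors of $S_{\bP}$ between $A$ and $B$.
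  By~\eqref{eq-sizes}, we have
  \[
    P_1\cdots P_k\gg x^{\kappa-\theta-3\eta},\qquad\text{hence}\qquad
    UP_1\cdots P_k\geq x^{\kappa}.
  \]
  Since $M\geq U$, there is a least $j\in\{0,\ldots,k\}$ with
  $MP_1\cdots P_j\geq x^\kappa$. Put
  \[
    Z_1=MP_1\cdots P_j,\qquad Z_2=LP_{j+1}\cdots P_k.
  \]
  Then $Z_2\geq x^\kappa$ as well. If $j=0$, this holds because
  $L\geq U$. If $j\geq 1$, minimality gives
  $Z_1\leq x^{\kappa+2\eta}$, and so by~\eqref{eq-param}
  \[
    Z_2\gg \frac{xP_1\cdots P_k}{x^{\kappa+2\eta}}
    \gg x^{1-\theta-5\eta}\geq x^{\kappa+3\eta}.
  \]

  The products $AS_{P_1}\cdots S_{P_j}$ and
  $BS_{P_{j+1}}\cdots S_{P_k}$ have the form $\sum c_n\chi(n)$, with $n$
  of size $Z_1^{1/d}$ and $Z_2^{1/d}$ respectively. Their coefficients
  are bounded, for the same reason as $w$. By the Cauchy--Schwarz
  inequality and (3), the left side of~\eqref{eq-goal} is
  \[
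    \ll 1+R_{\bP}^dx^{-c}\cdot Z_1Z_2x^{-\kappa}
    \ll x^{1-c-\kappa}V^d=x^{1-\theta-c}.
  \]
  This proves the claim.

  Lemma~\ref{lm-vaughan} and (2) now give
  $\sum\Lambda(n)f(n)=o(x^{1-\theta})$. Together with (1) and
  Proposition~\ref{pr-hecke}, this yields
  \[
    \sum_{n\in\NN}\Lambda(n)W\Bigl(\frac nX\Bigr)\nu(n)\gg x^{1-\theta}.
  \]
  Since $\nu\ll 1$, the higher powers of prime ideals contribute
  $O(x^{1/2+\eps})$, and each prime element contributes $O(\log x)$. The
  result follows.
\end{proof}

\section{The generic case}\label{sec-generic}

We assume here that $t(\alpha)\geq d/2$. We take
\[
  g=1,\qquad \eta=\frac{1-3\theta}{20},\qquad
  \kappa=\frac{1+\theta}{2}+2\eta,
\]
which satisfy~\eqref{eq-param}. We choose $W_0$ with support in
$\{|y|\leq c_0\}$, where $c_0>0$ is a small constant.

\subsection{A progression of moduli}

The next lemma replaces the theory of continued fractions. Its first
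step is the usual argument on divergent trajectories in rank one
(compare Dani~\cite{Dani}).

\begin{lemma}\label{lm-basis}
  For an unbounded set of $Y\geq 1$, there is an $\OO$-basis
  $(q',a')$, $(q'',a'')$ of $\OO^2$ such that $q'$ is coprime to
  $\gamma$, $q''$ has size $Y$, and
  \[
    |q'|\ll Y,\qquad |q'\alpha-a'|\ll Y^{-1},\qquad
    |q''\alpha-a''|\ll Y^{-1}.
  \]
  If $\alpha$ is badly approximable, this holds for all $Y\geq 1$.
\end{lemma}

\begin{proof}
  The map $(q,a)\mapsto(q/Y,Y(q\alpha-a))$ sends $\OO^2$ to a lattice of
  covolume $1$ in $K_\infty^2$. We call
  $\max(|q|/Y,Y|q\alpha-a|)$ the \emph{length} of $(q,a)$, and we let
  $\lambda(Y)$ be the least length of a non-zero pair. If $\alpha$ is
  badly approximable, then $\lambda(Y)\gg 1$ for all $Y\geq 1$.

  We claim that in any case $\lambda(Y)$ does not tend to $0$. Suppose
  that it does. A non-zero pair of length $<1/2$ has $q\neq 0$. The
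  determinant of two such pairs is an element $\Delta\in\OO$ with
  $|\Delta|<1$, so it vanishes. Hence, for each large $Y$, all these
  pairs have the same ratio $a/q\in K$. This ratio is a locally constant
  function of $Y$, so it equals a fixed $\xi\in K$ for all large $Y$.

  Let $t'\geq d/2$ be the number of $\sigma$ with
  $\sigma(\alpha)\neq\sigma(\xi)$. A shortest pair satisfies
  $|\sigma(q)|\ll\lambda(Y)/Y$ for these $\sigma$, and
  $|\sigma(q)|\leq\lambda(Y)Y$ for the others. Therefore
  \[
    1\leq N(q)\ll\lambda(Y)^dY^{d-2t'}\leq\lambda(Y)^d.
  \]
  This contradiction proves the claim.

  Now let $Y$ be such that $\lambda(Y)\gg 1$. By Minkowski's second
  theorem, there are $2d$ pairs of length $O(1)$ that are linearly
  independent over $\Qq$. Two of them are linearly independent over $K$,
  and their determinant $\Delta\neq 0$ satisfies $|\Delta|\ll 1$. Taking
  coordinates with respect to these two pairs identifies $\OO^2$ with a
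  free $\OO$-module lying between $\OO^2$ and $\Delta^{-1}\OO^2$. There
  are finitely many such modules in all. Fixing a basis for each of
  them, we obtain an $\OO$-basis $(q',a')$, $(q'',a'')$ of $\OO^2$ with
  both lengths $O(1)$.

  The determinant of this basis is a bounded unit, so it has size $1$.
  It follows that $\max(|\sigma(q')|,|\sigma(q'')|)\gg Y$ for every
  $\sigma$. If $c_1>0$ is a small enough constant, then for each
  $\sigma$ at most one $j\in\{0,\ldots,d\}$ satisfies
  $|\sigma(q''+jq')|<c_1Y$. Adding a suitable multiple of the first pair
  to the second, we can therefore make $q''$ have size $Y$.

  Lastly, $q'$ and $q''$ are coprime. By the Chinese Remainder Theorem,
  there is a bounded $j\in\OO$ for which $q'+jq''$ is coprime to
  $\gamma$. We add $j$ times the second pair to the first.
\end{proof}

For such a value of $Y$, we define $X$ by $Y=X^{\kappa-\eta}$. For each
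rational integer $i$ divisible by $\gamma$ with
$X^\eta<i\leq 2X^{\eta}$, we put
\[
  q_i=q'+iq'',\qquad a_i=a'+ia''.
\]
There are $\gg X^\eta$ such indices. Each $q_i$ has size $X^\kappa$ and
is coprime to $\gamma a_iq''$. In particular, any common ideal divisor
of $q_i$ and $q_{i'}$ divides $i-i'$. We also have
\begin{equation}\label{eq-approx}
  \Bigl|\alpha-\frac{a_i}{q_i}\Bigr|\ll Y^{-2}=X^{-1-\theta-2\eta}.
\end{equation}

\subsection{Short character sums}

For a character $\chi$, we write
\[
  C_R(\chi)=\sum_{u\in\OO}W_0\Bigl(\frac uR\Bigr)\chi(u).
\]

\begin{lemma}\label{lm-modulus}
  There is a constant $c>0$ with the following property. For $X$ large
  enough, there is an index $i$ such that
  \[
    |C_R(\chi)|\leq R^dx^{-c}
  \]
  for all non-principal characters $\chi$ modulo $q_i$ and all values
  $R=R_{\bP}$.
\end{lemma}

\begin{proof}
  Put $\ell=\lceil 3/\eta\rceil$ and $c=\eta/(8d\ell)$. Fix a value of
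  $R$, and let $\BB$ be the set of indices $i$ for which the bound fails
  for some non-principal character $\chi_i$ modulo $q_i$. Since $R$
  takes $O(\log x)$ values, it suffices to prove that
  \begin{equation}\label{eq-bad}
    |\BB|\ll X^{3\eta/4+\eps}.
  \end{equation}

  We first show that $\chi_i$ has large conductor. Let $\chi_i$ be
  induced by the primitive character $\chi_i^*$ modulo $\ff_i$. By
  M\"obius inversion,
  \[
    C_R(\chi_i)=\sum_{\substack{\fe\mid q_i\\ (\fe,\ff_i)=1}}\mu(\fe)
    \sum_{u\in\fe}W_0\Bigl(\frac uR\Bigr)\chi_i^*(u).
  \]
  Split the inner sum into the $N\ff_i$ cosets of $\fe\ff_i$, and apply
  Lemma~\ref{lm-lattice} (2). The main terms cancel, because $\chi_i^*$
  has sum zero on $\fe/\fe\ff_i\simeq\OO/\ff_i$. Each error term is
  $O(1)$, so $C_R(\chi_i)\ll x^{\eps}N\ff_i$. As
  $R^dx^{-c}\geq x^{3\eta/4}$, we deduce that $N\ff_i\geq x^{\eta/2}$.
  The least positive rational integer in $\ff_i$ is therefore at least
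  $X^{\eta/2}$.

  Suppose that $i,i'\in\BB$ and that $\chi_i\overline{\chi_{i'}}$ is
  principal modulo $q_iq_{i'}$. Then $\ff_i=\ff_{i'}$, and this ideal
  divides $i-i'$. For each $i$, this leaves $O(X^{\eta/2})$ values of
  $i'$.

  We now lengthen the sum by taking a power. With $Z=R^{\ell}$, we have
  $Z^d\geq x^3$ and
  \[
    C_R(\chi)^{\ell}=\sum_n c_n\chi(n),
  \]
  where the coefficients $c_n\ll x^\eps$ do not depend on $\chi$ and are
  supported on elements of size $Z$. Fix a smooth compactly supported
  $F\geq 0$ such that $F(n/Z)\geq 1$ whenever $c_n\neq 0$. For suitable
  complex numbers $z_i$ of modulus $1$, we have
  \[
    |\BB|\,Z^dx^{-c\ell}\leq\sum_{i\in\BB}|C_R(\chi_i)|^\ell
    =\sum_nc_n\sum_{i\in\BB}z_i\chi_i(n).
  \]
  The Cauchy--Schwarz inequality gives
  \[
    |\BB|^2Z^{2d}x^{-2c\ell}\ll x^\eps Z^d\sum_{i,i'\in\BB}
    \Bigl|\sum_nF\Bigl(\frac nZ\Bigr)
    \chi_i(n)\overline{\chi_{i'}(n)}\Bigr|.
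  \]
  The inner sum is always $O(Z^d)$. If $\chi_i\overline{\chi_{i'}}$ is
  not principal, we split the sum into classes modulo $q_iq_{i'}$. The
  main terms in Lemma~\ref{lm-lattice} (2) cancel again, and the sum is
  $\ll N(q_iq_{i'})\ll x^2\leq Z^dx^{-1}$. Hence
  \[
    |\BB|^2x^{-2c\ell}\ll
    x^\eps\bigl(|\BB|X^{\eta/2}+|\BB|^2x^{-1}\bigr).
  \]
  Since $x^{2c\ell}=X^{\eta/4}$, the last term is negligible compared
  with the left side, and~\eqref{eq-bad} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{th-main} in the generic case}

Let $(q,a)=(q_i,a_i)$, where $i$ is given by Lemma~\ref{lm-modulus}. With
$w$ as in~\eqref{eq-w}, we define for $n\in\OO$
\[
  \nu(n)=\sum_{\substack{v\equiv an\mods{q}\\ (v,q)=1}}w(v).
\]
Suppose that $n\in\NN$ and $\nu(n)>0$. Then $an=qb+v$, where $b\in\OO$
and $|v|\ll c_0V$ with a constant independent of $c_0$.
By~\eqref{eq-approx},
\[
  |n\alpha-b|=\Bigl|n\Bigl(\alpha-\frac aq\Bigr)+\frac vq\Bigr|
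  \ll X^{-\theta-2\eta}+c_0X^{-\theta}.
\]
Thus $\|n\alpha\|\leq X^{-\theta}$ if $c_0$ is small and $X$ is large.
It remains to check the assumptions of Proposition~\ref{pr-criterion}.

Let $\chi$ be a uniformly chosen character modulo $q$. Then
$|\chi(\gamma)|=1$, since $q$ is coprime to $\gamma$. By orthogonality,
\[
  \nu(n)=\sum_{\bP}\EE\bigl(\overline{\chi(an)}\,
  C_{R_{\bP}}(\chi)S_{\bP}(\chi)\bigr).
\]
Let $\nu^\flat$ be the contribution of the principal character $\chi_0$,
and let $\nu^\sharp$ be the rest. We put
$D_{\bP}=\overline{\chi(a)}C_{R_{\bP}}(\chi)$ for $\chi\neq\chi_0$, and
$D_{\bP}=0$ for $\chi=\chi_0$. Assumption (4) is then
Lemma~\ref{lm-modulus}.

For (1), Lemma~\ref{lm-lattice} (1) shows that each class modulo $q$
contains $O(1)$ elements of size $V$, so $\nu\ll 1$. By M\"obius
inversion and Lemma~\ref{lm-lattice} (2),
\[
  C_R(\chi_0)=R^d\,\frac{\varphi(q)}{N(q)}\int W_0+O(x^\eps)
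  \asymp R^d\,\frac{\varphi(q)}{N(q)}.
\]
Only $O(1)$ elements of $\PP$ divide $q$. By~\eqref{eq-mass}, the
function $\nu^\flat$ is therefore a constant
$\asymp x^{\kappa-\theta}/N(q)\asymp x^{-\theta}$ on the elements coprime
to $q$, and it is zero elsewhere. Every prime element of $\NN$ has norm
larger than $N(q)$, so it is coprime to $q$.

For (2), note that $\nu^\sharp$ is bounded and periodic modulo $q$, has
mean zero, and is supported on the elements coprime to $q$. If $\fm$ is
not coprime to $q$, the sum in (2) vanishes. Otherwise we split it into
the $N(q)$ cosets of $q\fm$, and we apply Lemma~\ref{lm-lattice} (2) to
\begin{equation}\label{eq-wj}
  W^{[j]}(y)=W(y)(\log N(Xy))^j,
\end{equation}
whose derivatives are $O(\log x)$. The main terms cancel. The error
terms are $O(x^{-A})$ for every $A$, since $N(q\fm)\ll x^{1-4\eta}$.

For (3), orthogonality bounds the expectation by a constant times the
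number of pairs $n\equiv n'\mods{q}$ of size $Z^{1/d}$. By
Lemma~\ref{lm-lattice} (1), this number is
$\ll Z(1+Z/N(q))\ll Z^2x^{-\kappa}$.

Proposition~\ref{pr-criterion} now gives the theorem for generic
$\alpha$. When $\alpha$ is badly approximable, every $Y$ is allowed in
Lemma~\ref{lm-basis}, and hence so is every large $X$.\qed

\section{The degenerate case}\label{sec-degenerate}

We now assume that $0<t=t(\alpha)<d/2$. We can then write
\[
  \alpha=\frac ag+\beta,
\]
where $a\in\OO$, $g$ is a positive rational integer, and the set
$T=\{\sigma\,\mid\,\sigma(\beta)\neq 0\}$ has $t$ elements. We use this
value of $g$ in Section~\ref{sec-weights}, together with
\[
  H=X^{1+\theta},\qquad \kappa=\frac{t(1+\theta)}{d},\qquad
  \eta=\min\Bigl(\frac{1-3\theta}{20},\frac{\kappa-\theta}{3}\Bigr).
\]
The assumption $\theta(d-t)<t$ says exactly that $\kappa>\theta$. Since
also $\kappa<(1+\theta)/2$, the conditions~\eqref{eq-param} hold. Note
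that $H^t=x^\kappa$.

The set $T$ is stable under complex conjugation, so it gives a
decomposition of real algebras $K_\infty=K_T\times K_{T'}$ with
$\dim K_T=t$. We write $y=(y_T,y_{T'})$ accordingly. On $K_T$, the
absolute value, the notion of size and the trace $\Tr$ are defined using
only the embeddings in $T$.

The group $G=K_T^\times$ will take the place of $(\OO/q\OO)^\times$.
Each unitary character $\chi$ of $G$ has a \emph{frequency}
$\lambda\in K_T$, defined by
\[
  \chi(\exp z)=e(\Tr(\lambda z))\qquad(z\in K_T).
\]
For $y\in K_\infty^\times$, we abbreviate $\chi(y_T)$ to $\chi(y)$.

\subsection{Short exponential sums}

There is no modulus to choose here, but the short sums can be estimated
individually. For a fixed $W_0\in C_c^\infty(K_\infty^\times)$, put
\[
  C'_R(\chi)=\sum_{u\equiv -a\mods{g}}W_0\Bigl(\frac uR\Bigr)\chi(u)
  -\frac{1}{g^d}\int_{K_\infty}W_0\Bigl(\frac uR\Bigr)\chi(u)\,du.
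\]

\begin{lemma}\label{lm-weyl}
  Let $B\geq 1$ be fixed and $\delta=2^{-B-5}$. If $R$ is large and the
  frequency of $\chi$ satisfies $|\lambda|\leq R^B$, then
  $C'_R(\chi)\ll R^{d-\delta}$.
\end{lemma}

\begin{proof}
  We have $\chi(Ry)=\chi(R)\chi(y)$ and
  $\|W_0\chi\|_A\ll(1+|\lambda|)^A$. If $|\lambda|\leq R^{1/2}$, then
  Lemma~\ref{lm-lattice} (2) with $A=d+1$ gives
  $C'_R(\chi)\ll R^{(d-1)/2}$.

  Assume now that $|\lambda|>R^{1/2}$. Up to a factor of modulus $R^d$,
  the integral is the Fourier transform at $\chi$ of a fixed function in
  $C_c^\infty(G)$. It is therefore $\ll R^d/|\lambda|$.

  To estimate the sum, let $j$ be the integer such that
  \[
    R^{-3/2}<|\lambda|R^{-j}\leq R^{-1/2},
  \]
  so that $2\leq j\leq B+2$. Put
  \[
    \rho=R^{-\delta},\qquad L=\lfloor\rho R\rfloor,\qquad
    h(y)=|\lambda|^{-1}\Tr(\lambda y_T^{-j}).
  \]
  Fix a compact neighbourhood of the support of $W_0$ in
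  $K_\infty^\times$. The differential of $h$ at $y$ is
  \[
    z\mapsto -j|\lambda|^{-1}\Tr(\lambda y_T^{-j-1}z_T).
  \]
  On this neighbourhood it has norm $\asymp 1$, and the second
  derivatives of $h$ are bounded, uniformly in $\lambda$. The part of
  the neighbourhood where $|h|\ll\rho$ thus has measure $O(\rho)$.

  Partition the class $-a+g\OO$ into segments
  $\{u_0+g\ell\,\mid\,1\leq\ell\leq L\}$. There are $O(R^d/L)$ segments
  on which $W_0(u/R)$ is not identically zero. On each of them, both
  $W_0(u/R)$ and $h(u/R)$ vary by $O(\rho)$. We discard the segments for
  which $|h((u_0+g\ell)/R)|\leq\rho$ for some real $\ell\in[0,L]$. The
  bound $|h(u/R)|\ll\rho$ holds on a unit ball around each of their
  points, so they contain $O(\rho R^d)$ points in total.

  On any remaining segment, we have
  $\chi(u_0+g\ell)=\chi(u_0)e(f(\ell))$, where
  \[
    f(\ell)=\Tr\bigl(\lambda\log(1+g\ell/u_{0,T})\bigr),\qquad
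    |f^{(j)}(\ell)|=(j-1)!\,g^j\,\frac{|\lambda|}{R^j}\,
    \Bigl|h\Bigl(\frac{u_0+g\ell}{R}\Bigr)\Bigr|.
  \]
  Hence $\Delta\leq|f^{(j)}|\ll\rho^{-1}\Delta$ with
  $\Delta=\rho|\lambda|R^{-j}$. We have $\Delta\leq R^{-1/2}$ and
  $\Delta L^2\gg R^{1/2-3\delta}$. Since
  $2^{-j}\leq 1/(2^j-2)\leq 2^{1-j}$, Lemma~\ref{lm-vdc} gives
  \[
    \sum_{1\leq\ell\leq L}e(f(\ell))
    \ll L\bigl(\rho^{-1}\Delta^{2^{-j}}+(\Delta L^2)^{-2^{1-j}}\bigr)
    \ll\rho L.
  \]
  Replacing $W_0(u/R)$ by a constant on the segment also costs
  $O(\rho L)$. Summing over the segments gives the bound $O(\rho R^d)$.
\end{proof}

\subsection{An archimedean weight}

Let $0<c_0<1$ be a small constant. Fix $\phi\in C_c^\infty(K_T)$,
supported in $\{|z|\leq c_0\}$, such that $\phi(0)=1$ and both $\phi$
and its Fourier transform $\widehat{\phi}$ are non-negative. A
normalised self-convolution of an even non-negative bump function will
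do.

Define $\Phi$ on $G$ by $\Phi(\exp z)=\phi(Hz)$ for $|z|\leq 1$, and by
$\Phi=0$ elsewhere. With a suitable Haar measure, the Fourier transform
of $\Phi$ at a character of frequency $\lambda$ is
$H^{-t}\widehat{\phi}(\lambda/H)\geq 0$. Since $\Phi(1)=1$, Fourier
inversion provides a random character $\chi$ of $G$ such that
\begin{equation}\label{eq-bochner}
  \Phi(y)=\EE(\chi(y))\qquad (y\in G).
\end{equation}
For $Z\geq 1$, the characters with $|\lambda|\leq Z$ have Haar measure
$O(Z^t)$. As $H\leq x^2$, the rapid decay of $\widehat{\phi}$ shows that
$|\lambda|\leq x^3$ with probability $1-O(x^{-2})$.

The element $(X,X^{-\theta})$ of $K_T\times K_{T'}$ has norm
$X^{t-\theta(d-t)}=V^d$. There is therefore a unit
$\upsilon\equiv 1\mods{g}$ such that
\[
  |\sigma(\upsilon)|\asymp \frac XV\quad(\sigma\in T),\qquad
  |\sigma(\upsilon)|\asymp \frac{X^{-\theta}}{V}\quad(\sigma\notin T).
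\]
We put $\zeta=\upsilon_T/(g\beta_T)\in G$, which has size $X/V$.

Let $n\in\NN$ and $s=\varpi_1\cdots\varpi_k$ with $\varpi_i\in\PP(P_i)$.
If $\Phi(\zeta u_Ts_T/n_T)\neq 0$, then $u_T/R_{\bP}$ lies in a fixed
compact subset of $G$, which does not depend on $c_0$. We take
\[
  W_0(y)=W_1(y_T)W_2(y_{T'}),
\]
with both factors non-negative. Here $W_1\in C_c^\infty(G)$ equals $1$
on that compact set, and $W_2\in C_c^\infty(K_{T'}^\times)$ is non-zero
and supported in $\{|y|\leq c_0\}$. With $w$ as in~\eqref{eq-w}, we
define for $n\in\NN$
\[
  \nu(n)=\sum_{v\equiv -a\mods{g}}w(v)\,
  \Phi\Bigl(\frac{\zeta v_T}{n_T}\Bigr).
\]

Suppose that $v$ contributes to this sum. Since
$n\equiv\upsilon\equiv 1\mods{g}$, the element $b=(an+\upsilon v)/g$
belongs to $\OO$, and
\[
  n\alpha-b=n\beta-\frac{\upsilon v}{g}.
\]
For $\sigma\in T$, the support of $\Phi$ gives
$|\sigma(n\alpha-b)|\ll c_0X/H=c_0X^{-\theta}$. For $\sigma\notin T$, we
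have $\sigma(\beta)=0$, and the support of $W_2$ gives the same bound.
These implied constants do not depend on $c_0$. If $c_0$ is small
enough, we conclude that $|n\alpha-b|\leq X^{-\theta}$.

Thus $\nu(n)>0$ implies $\|n\alpha\|\leq X^{-\theta}$. For large $X$,
the inequality $|n\alpha-b|\leq X^{-\theta}$ determines $b$, hence also
$v$, so that $0\leq\nu\ll 1$.

\subsection{Proof of Theorem~\ref{th-main} in the degenerate case}

We check the assumptions of Proposition~\ref{pr-criterion} for $\nu$ and
for the random character $\chi$ of~\eqref{eq-bochner}. Below, a sum over
$s$ means a sum over the tuples
$(\varpi_1,\ldots,\varpi_k)\in\prod\PP(P_i)$, with
$s=\varpi_1\cdots\varpi_k$. Since $s\equiv 1\mods{g}$, we have
\[
  \nu(n)=\sum_{\bP}\sum_s\sum_{u\equiv -a\mods{g}}
  W_0\Bigl(\frac{u}{R_{\bP}}\Bigr)
  \Phi\Bigl(\frac{\zeta u_Ts_T}{n_T}\Bigr).
\]
We define $\nu^\flat(n)$ by replacing the sum over $u$ with
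$g^{-d}\int du$, and we put $\nu^\sharp=\nu-\nu^\flat$.

By the choice of $W_1$, each integral in $\nu^\flat(n)$ is
$\asymp R_{\bP}^dH^{-t}$. Hence~\eqref{eq-mass} gives
$\nu^\flat(n)\asymp x^{-\theta}$ for all $n\in\NN$, which completes (1).

By~\eqref{eq-bochner}, the identity in (4) holds with
$D_{\bP}=\chi(\zeta)C'_{R_{\bP}}(\chi)$. This is always
$O(R_{\bP}^d)$. If $|\lambda|\leq x^3$, then~\eqref{eq-sizes} lets us
apply Lemma~\ref{lm-weyl} with $B=3d/\eta$. This gives (4) with
$c=\delta\eta/d$.

For (3), the expectation equals
\[
  \sum_{n,n'}c_n\overline{c_{n'}}\,\Phi(n_T/n'_T).
\]
In a non-zero term, we have $|\sigma(n-n')|\ll Z^{1/d}/H$ for
$\sigma\in T$, and $|\sigma(n-n')|\ll Z^{1/d}$ for $\sigma\notin T$. By
Lemma~\ref{lm-lattice} (1), the number of such pairs is
$\ll Z(1+ZH^{-t})\ll Z^2x^{-\kappa}$.

It remains to prove (2). The elements $n\in\fm$ with
$n\equiv 1\mods{g}$ form either the empty set or a coset of $g\fm$, and
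we may assume the latter. Let $W^{[j]}$ be as in~\eqref{eq-wj}, and let
$y\in G$ have size $X$. We can write
\[
  W^{[j]}\Bigl(\frac nX\Bigr)\Phi\Bigl(\frac{y}{n_T}\Bigr)
  =F\Bigl(\frac{n-y_0}{Y}\Bigr),\qquad y_0=(y,0),\quad Y=(X/H,X),
\]
where $F$ is supported in a fixed ball and has derivatives $O(\log x)$.
We have $N(Y)=x^{1-\kappa}\geq Ux^{4\eta}$. For every $A$,
Lemma~\ref{lm-lattice} (2) therefore gives
\begin{align*}
  \sum_{n\in\NN\cap\fm}W^{[j]}\Bigl(\frac nX\Bigr)
  \Phi\Bigl(\frac{y}{n_T}\Bigr)
  &=\frac{1}{N(g\fm)}\int_{K_\infty} W^{[j]}\Bigl(\frac nX\Bigr)
    \Phi\Bigl(\frac{y}{n_T}\Bigr)dn+O(x^{-A})\\
  &=\frac{x^{1-\kappa}}{N(g\fm)}\Psi\Bigl(\frac yX\Bigr)+O(x^{-A}),
\end{align*}
where the last equality defines $\Psi$. The substitution
$n=(y\exp(-z/H),Xz')$ shows that $\Psi$ is smooth, with derivatives
$O(\log x)$ on fixed compact subsets of $G$.

We apply this with $y=\zeta u_Ts_T$, which has size $X$ whenever
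$W_0(u/R_{\bP})\neq 0$. Up to a negligible error, the sum in (2) becomes
\[
  \frac{x^{1-\kappa}}{N(g\fm)}\sum_{\bP}\sum_s
  \Bigl(\sum_{u\equiv -a\mods{g}}F_s\Bigl(\frac{u}{R_{\bP}}\Bigr)
  -\frac{1}{g^d}\int F_s\Bigl(\frac{u}{R_{\bP}}\Bigr)du\Bigr),
\]
where
\[
  F_s(z)=W_0(z)\,\Psi\Bigl(\frac{\zeta R_{\bP}s_T}{X}\,z_T\Bigr).
\]
The element $\zeta R_{\bP}s_T/X$ has size $1$, so the derivatives of
$F_s$ are $O(\log x)$. Since $R_{\bP}^d\geq x^\eta$, another application
of Lemma~\ref{lm-lattice} (2) shows that each bracket is $O(x^{-A})$ for
every $A$. This proves (2).

Proposition~\ref{pr-criterion} thus applies for every large $X$, and the
proof of Theorem~\ref{th-main} is complete.\qed

\subsection{The obstruction}

We finish with the proof of Proposition~\ref{pr-converse}, where we only
assume that $0<t=t(\alpha)<d$. As before, choose $a\in\OO$ and an
integer $g\geq 1$ such that $\sigma(\alpha)=\sigma(a/g)$ for exactly
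$d-t$ embeddings. Let $\theta>0$, and suppose that~\eqref{eq-main} has
solutions with $N(\pi)$ arbitrarily large.

Since $\alpha\neq a/g$, we have $b/\pi\neq a/g$ once $N(\pi)$ is large.
Then $gb-a\pi$ is a non-zero element of $\OO$, and so
\[
  \frac{1}{g^dN(\pi)}\leq N\Bigl(\frac b\pi-\frac ag\Bigr)
  \ll N(\pi)^{-(1+\theta)(d-t)/d}.
\]
For the upper bound, we used~\eqref{eq-main} at the $d-t$ embeddings
above, and the bound $O(1)$ at the others. Letting $N(\pi)\to+\infty$,
we obtain $(1+\theta)(d-t)\leq d$, that is, $\theta\leq t/(d-t)$.\qed

\end{document}
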